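\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

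\title{A classification of anyonic lattice states\\ up to invertible phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two completely rational states of two-dimensional spin systems have the same anyon theory if and only if they differ by an invertible state, where phases are understood in the conical sense of Sopenko. In particular, a completely rational state without anyons is invertible. Our main tool is the standard form of a cone algebra, viewed as a cone glued to its mirror image.
\end{abstract}

\tableofcontents

\section{Introduction}

The anyon theory of a pure state $\psi$ of a spin system in the plane is the category $\cC(\psi)$ of its superselection sectors, i.e., of those representations that can be localized in an arbitrary cone \cite{Naa11,Oga22}. The central conjecture in the theory of two-dimensional topological order asserts that this braided tensor category determines the phase of $\psi$, up to stacking with an \emph{invertible} state \cite{Kit06,Wen16}. Its simplest instance says that a state without anyons is invertible.

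Much is known about the invariance of $\cC(\psi)$. Ogata proved that it is constant on gapped phases, assuming an approximate form of Haag duality \cite{Oga22}. It is trivial in the trivial phase \cite{NO22}, and more generally for invertible states \cite{BGNW25}. Sopenko has constructed indices for invertible states, and he has shown that if a state has an inverse at all, then its complex conjugate is one \cite{Sop24,Sop25}.

The conjecture goes in the opposite direction: from an equivalence of categories one has to produce a state and a local automorphism. The closest result known to us is due to Kim and Ranard \cite{KR24}. They transform a state into a string-net state by a circuit of constant depth, provided that it satisfies the entanglement bootstrap axioms exactly and has a gapped boundary. The latter condition excludes chiral states. There are also related results in conformal field theory. Douglas and Henriques state that a conformal net is invertible in the 3-category of conformal nets precisely if its index is one \cite[\S6]{DH11}, and Jones, Sopenko and Thorngren obtain non-trivial invertible quasi-local algebras from the Majorana and $E_8$ nets \cite{JST26}. These results concern nets that are covariant under diffeomorphisms of the circle, which the cone algebras of a lattice state are in general not.

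In this paper we consider states whose cone algebras satisfy Haag duality and the split property, and whose two-cone inclusion has finite index. Following \cite{KLM01} we call them \emph{completely rational}, see Definition~\ref{def:cr}. We do not assume a symmetry, an area law, or a gapped boundary. We use Sopenko's notion of a phase \cite{Sop25}, in which locality is measured by the opening angles of cones, see Definition~\ref{def:phase}. In this setting we prove the conjecture.

\begin{theorem}\label{thm:main}
For completely rational states $\psi_1$ and $\psi_2$, the following are equivalent.
\begin{enumerate}[\normalfont(a)]
\item $\cC(\psi_1)$ and $\cC(\psi_2)$ are equivalent as braided $\mathrm{C}^*$-tensor categories.
\item There is an invertible, completely rational state $\zeta$ such that $\psi_1$ and $\zeta\otimes\psi_2$ are in the same phase.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
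A completely rational state is invertible if and only if it has no non-trivial irreducible sector.
\end{corollary}

The new statement is the implication from (a) to (b). As far as we know, it was open even in the special case of Corollary~\ref{cor:main}. We stress that Sopenko's equivalence relation is a priori coarser than the one generated by finite-time evolutions with local Hamiltonians, and that we make no claim about the latter, see Remark~\ref{rem:scope}.

Our method has parallels with the construction of the stringor representation by Kristel, Ludewig and Waldorf \cite{KLW23}, which in turn builds on ideas of Stolz and Teichner. There, a circle is cut into two arcs, and two principles are combined. First, by duality, an operation that is invisible on one arc is carried out inside the von Neumann algebra of the other arc. Second, the standard form of this algebra describes the arc together with its mirror image, and the canonical implementation of a symmetry of the arc implements the doubled symmetry \cite[\S5 \& Appendix A]{KLW23}. The same view of the standard form underlies the coordinate-free conformal nets of \cite{BDH15}.

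Both principles have counterparts on the circle of directions in the plane, with anyons in the role of paths in the spin group. The mirror image is no longer part of the given system. Instead, the standard form \emph{creates} a small bubble consisting of $\psi_2$ and its complex conjugate $\overline{\psi_2}$, and the canonical implementations of the anyons show that this bubble satisfies duality (Section~\ref{sec:fold}). We place such bubbles on top of $\psi_1$, and condense the anyons of $\psi_1$ against those of $\overline{\psi_2}$. The condensate is the state $\zeta$ (Section~\ref{sec:condensate}). Duality then shows that creating a bubble and merging two bubbles are local operations. Once all bubbles are merged, $\psi_1$ has become $\zeta\otimes\psi_2$ (Section~\ref{sec:circuit}).

That $\zeta$ should arise by condensation is physics folklore, and the condensation itself is the construction of Longo and Rehren \cite{LR95}. Section~\ref{sec:twocone} adapts arguments of Kawahigashi, Longo and M\"uger \cite{KLM01} to nets without covariance. The standard form of a half-plane was used by Sopenko \cite{Sop25} for states that are already known to be invertible.

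\section{Lattice states and their sectors}\label{sec:states}

All Hilbert spaces in this paper are separable. A \emph{spin system} is a locally finite family of sites in $\R^2$, each carrying a full matrix algebra. Its algebra of observables $\fA$ is the $\mathrm{C}^*$-tensor product of these matrix algebras. Spin systems and their states are \emph{stacked} by taking tensor products. A pure product state is called \emph{trivial}, and the stack of $\psi$ with a trivial state is a \emph{trivial extension} of $\psi$.

We fix a countable dense subset $D\subseteq S^1$. An \emph{arc} is a half-open interval $I=[p,q)\subseteq S^1$ with distinct end points in $D$. Its complement $I'$ is again an arc. Two arcs are \emph{separated} if their closures are disjoint. Every site has a direction in $S^1$, which for sites at the origin we declare to be $1$. We write $\fA(I)$ for the algebra of the sites with direction in $I$, so that $\fA=\fA(I)\otimes\fA(I')$. An automorphism is \emph{supported in} $I$ if it has the form $\alpha\otimes\id$ in this decomposition.

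\begin{definition}\label{def:phase}
An \emph{$\varepsilon$-circuit} is an automorphism $\alpha\circ\beta\circ\Ad(u)$, where $u\in\fA$ is unitary, and each of $\alpha$ and $\beta$ is a finite product of automorphisms supported in disjoint arcs of length less than $\varepsilon$. Two pure states are \emph{in the same phase} if, for every $\varepsilon>0$, they have trivial extensions that are related by an $\varepsilon$-circuit. A pure state is \emph{invertible} if its stack with some pure state is in the phase of a trivial state.
\end{definition}

This is the definition of \cite[\S2]{Sop25}, written for cones with apex at the origin. For a pure state $\psi$, we identify $\fA$ with its image in the GNS representation and consider the injective factors $X(I):=\fA(I)''$. We always assume that they are properly infinite, which can be achieved by a trivial extension. They form a net in the following sense.

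\begin{definition}\label{def:cr}
A \emph{net} assigns to every arc $I$ a properly infinite injective factor $X(I)$ on a Hilbert space $H_X$, such that $X(I)=X(I_1)\vee X(I_2)$ whenever $I$ is the disjoint union of arcs $I_1$ and $I_2$. It is \emph{completely rational} if it has the following properties.
\begin{enumerate}[(i)]
\item \emph{Duality:} $X(I)'=X(I')$ for all arcs $I$.
\item \emph{Split property:} if $A$ and $B$ are separated, then there is a type I factor between $X(A)$ and $X(B)'$. Equivalently, $X(A)\vee X(B)$ is naturally isomorphic to $X(A)\vt X(B)$.
\item \emph{Finite index:} if $A$ and $B$ are separated, with complementary arcs $C_1$ and $C_2$, then
\[
R(A,B):=X(A)\vee X(B)\;\subseteq\;\bigl(X(C_1)\vee X(C_2)\bigr)'=:\widehat R(A,B)
\]
is a subfactor of finite index.
\end{enumerate}
A pure state is \emph{completely rational} if its net is.
\end{definition}

\begin{example}
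Trivial states with infinitely many qubits in every cone are completely rational, with index one. For the toric code, the three properties are established in \cite{Naa13} and the references therein, with slightly different conventions for cones; the index is four. By Lemma~\ref{lem:realization} below, every completely rational conformal net gives rise to a completely rational state with the same index.
\end{example}

A \emph{sector} of a completely rational state is a representation $\rho$ of $\fA$ whose restriction to each $\fA(I)$ extends normally to $X(I)$. Given an arc $I$, every sector is unitarily equivalent to one that is \emph{localized in} $I$, meaning that it acts on $H_X$ and is the identity on $\fA(I')$. We write $\rho_I$ for such a representative. By duality, $\rho_I$ is an endomorphism of $X(K)$ for every arc $K\supseteq I$. Moreover, the intertwiners between two sectors localized in $K$ are precisely the intertwiners between the corresponding endomorphisms of $X(K)$. Composition of endomorphisms, with the usual braiding by charge transport \cite{FRS89,Oga22}, makes the sectors localized in a fixed arc into a braided $\mathrm{C}^*$-tensor category. We let $\cC(\psi)$ be the subcategory of finite direct sums of irreducible sectors. It is a unitary fusion category by Proposition~\ref{prop:twocone}.

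All automorphisms in our circuit will be obtained from the next lemma. We say that a representation $\pi$ of $\fA$ \emph{satisfies duality for} an arc $S$ if $\pi(\fA(S))''=\pi(\fA(S'))'$ and this algebra is a properly infinite factor.

\begin{lemma}\label{lem:local}
Suppose that $\pi_1$ and $\pi_2$ satisfy duality for $S$, and that their restrictions to $\fA(S')$ are quasi-equivalent. Then $\pi_2\cong\pi_1\circ\alpha$ for an automorphism $\alpha$ supported in $S$.
\end{lemma}

\begin{proof}
Quasi-equivalent representations with properly infinite commutants are unitarily equivalent, so we may assume that $\pi_1=\pi_2$ on $\fA(S')$. By duality, $\pi_1(\fA(S))$ and $\pi_2(\fA(S))$ are then weakly dense in the same factor $M$. A theorem of Powers \cite[\S3]{Pow67} states that two isomorphic, weakly dense UHF subalgebras of a factor $M$ on a separable Hilbert space are conjugate by a unitary $u\in M$. Hence $\pi_2=\Ad(u)\circ\pi_1\circ\alpha$ on $\fA(S)$, for an automorphism $\alpha$ of $\fA(S)$. As $u$ commutes with $\pi_1(\fA(S'))$, the same equation holds on all of $\fA$.
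\end{proof}

We also need some subfactor theory, for which we refer to \cite{Lon94,LR95,BKLR15}. The index always means the minimal index. It is multiplicative in towers and under tensor products, and it does not change when passing to commutants. The dimension of an endomorphism $\rho$ of $N$ is $d(\rho)=[N:\rho(N)]^{1/2}$.

A \emph{Q-system} $(\theta,w,x)$ on a properly infinite factor $N$ consists of an endomorphism $\theta$, an isometry $w\in\Hom(\id,\theta)$, and an element $x\in\Hom(\theta,\theta^2)$, such that
\[
w^*x=\theta(w^*)x=1,\qquad x^2=\theta(x)x,\qquad xx^*=\theta(x^*)x,
\]
and such that $\delta:=x^*x$ is a scalar. Its \emph{extension} is the von Neumann algebra $\widehat N=Nv$, whose \emph{generator} $v$ satisfies
\begin{equation}\label{eq:relations}
vn=\theta(n)v\quad(n\in N),\qquad v^2=xv,\qquad v^*=w^*x^*v,\qquad w^*v=1 .
\end{equation}
We use the following standard facts.
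\begin{enumerate}[(Q1)]
\item The formula $\gamma(nv):=\theta(n)x$ defines a normal embedding $\gamma:\widehat N\to N$. The coefficient $n=w^*\gamma(nv)$ is unique and depends normally on $nv$. Hence a normal representation of $N$, together with an operator satisfying \eqref{eq:relations}, defines a normal representation of $\widehat N$.
\item If the Q-system is \emph{connected}, i.e., $\Hom(\id,\theta)=\C w$, then $N\subseteq\widehat N$ is an irreducible subfactor of index $\delta=d(\theta)$. In particular, the representations in (Q1) are then faithful. Every irreducible subfactor of finite index arises in this way. If $E$ is its conditional expectation, then the possible generators are the elements $v$ with $E(vv^*)=1$ and $y=E(yv^*)v$ for all $y\in\widehat N$. They are unique up to left multiplication by a unitary of $N$, and satisfy $v^*v=\delta$ and $\theta(n)=E(vnv^*)$.
\item Suppose that the endomorphisms of two Q-systems commute, and that each fixes the operators $w$ and $x$ of the other system. Then the \emph{product} $(\theta_1\theta_2,w_1w_2,x_1x_2)$ is a Q-system with $\delta=\delta_1\delta_2$. If $v_1$ and $v_2$ are commuting solutions of the respective relations \eqref{eq:relations}, then $v_1v_2$ is a solution for the product, and $v_1,v_2\in Nv_1v_2$.
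\end{enumerate}

\section{The two-cone inclusion}\label{sec:twocone}

In this section, $X$ is the net of a completely rational state. We show that its anyons account for all of $\widehat R(A,B)$. For conformal nets this is due to \cite{KLM01}. Since we have neither covariance nor a PCT symmetry, we give the proofs.

\begin{lemma}\label{lem:generator}
The subfactor $R(A,B)\subseteq\widehat R(A,B)$ is irreducible, and its index $\mu$ does not depend on $A$ and $B$. A generator for the pair $(A,B)$ is also a generator for every larger pair of separated arcs.
\end{lemma}

\begin{proof}
An element of the relative commutant commutes with $\fA$, and so it is a scalar. Let $A^+$ be the union of $A$ and an adjacent arc $a$, still separated from $B$. We mark everything that belongs to $(A^+,B)$ with a plus sign. Duality gives $X(A^+)\cap X(a)'=X(A)$. Together with the split property, we obtain
\[
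R^+\cap X(a)'=R\qquad\text{and}\qquad\widehat R^+\cap X(a)'=\widehat R .
\]
The conditional expectation $E^+$ is $X(a)$-bilinear. It therefore restricts to a conditional expectation $\widehat R\to R$, which equals $E$ by irreducibility.

Let $v$ be a generator for $(A,B)$, and let $e^+$ be the Jones projection of $E^+$. Since $E^+(vv^*)=1$, the element $v^*e^+v$ is a projection. The dual expectation sends it to $v^*v/\mu^+=\mu/\mu^+$. Hence $\mu\leq\mu^+$. Passing to commutants replaces each pair of arcs by the complementary pair, and the same argument gives $\mu^+\leq\mu$. It follows that $v^*e^+v=1$, which says that $v$ is a generator for $(A^+,B)$. Finally, any two ordered pairs of separated arcs are connected by finitely many steps that enlarge or shrink one arc at one end.
\end{proof}

\begin{proposition}\label{prop:twocone}
There are only finitely many classes of irreducible sectors $\lambda$. Each has finite dimension $d_\lambda$ and a conjugate sector $\bar\lambda$. The Q-system of $R(A,B)\subseteq\widehat R(A,B)$ has the endomorphism $\theta\cong\bigoplus_\lambda\lambda_A\otimes\bar\lambda_B$. In particular,
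\[
\mu=\sum_\lambda d_\lambda^2\qquad\text{and}\qquad\widehat R(A,B)=\bigoplus_\lambda R(A,B)\,r_\lambda ,
\]
where $r_\lambda$ spans the one-dimensional space $\Hom(\id,\lambda_A\bar\lambda_B)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We identify $R$ with $X(A)\vt X(B)$, and we let $\Pi$ be the representation of $\fA\otimes\fA$ on $H_X\otimes H_X$ that is given by $\theta$ on $\fA(A)\otimes\fA(B)$ and by the identity on $\fA(A')\otimes\fA(B')$. If we enlarge $A$ by an arc $a$ and keep the generator $v$, then $\theta^+$ extends $\theta$. It also fixes $X(a)$, because $v$ commutes with $X(a)$. So $\Pi$ does not change, and the same holds for $B$. Consequently, the unitary equivalence class of $\Pi$ is independent of $(A,B)$. Since $A'$ and $B'$ can each be any given arc, the restrictions of $\Pi$ to both tensor factors are sectors.

By duality, the commutant of $\Pi$ is the finite-dimensional algebra $\Hom(\theta,\theta)$. Thus $\Pi$ is a sum of irreducible representations $\Pi_1,\dots,\Pi_k$. Each of them restricts to a factor representation of $\fA\otimes1$.

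\emph{Step 2.} Let $\rho$ be an irreducible representation that can be localized both in $A$ and in $B$. A unitary $u\in\Hom(\rho_B,\rho_A)$ lies in $\widehat R$, and so $u=tv$ with $0\neq t\in R$. For $y\in\fA(A)$ we have $uy=\rho_A(y)u$, and hence $t\theta(y)=\rho_A(y)t$. Thus $t$ intertwines the restriction of $\Pi$ to $\fA\otimes1$ with a multiple of $\rho$. It follows that one of the $\Pi_j$ restricts to a multiple of $\rho$. In particular, there are at most $k$ irreducible sectors.

\emph{Step 3.} We claim that every sector $\pi$ is a direct sum of irreducible sectors; compare \cite[Appendix C]{KLM01}. For each of the countably many arcs $I$, choose a type I factor $N_I$ between $X(I)$ and the algebra of a larger arc. Let $\mathcal{K}_I\subseteq N_I$ be its ideal of compact operators. We disintegrate $\pi$ along a maximal abelian subalgebra of $\pi(\fA)'$, together with its extensions to the separable $\mathrm{C}^*$-algebras $\fA(I)+\mathcal{K}_I$. Almost every fibre is irreducible on $\fA$ and non-degenerate on all $\mathcal{K}_I$. Such a fibre extends normally from $\fA(I)+\mathcal{K}_I$ to $N_I$, and so it is a sector. By Step 2 only finitely many classes occur, and the direct integral is a direct sum.

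\emph{Step 4.} By Step 3 we have $\Pi_j\cong\rho_j\otimes\sigma_j$ with irreducible sectors $\rho_j$ and $\sigma_j$, which we localize in $A$ and $B$. By duality, there are isometries $s_j\in R$ with $\theta=\sum_j s_j(\rho_j\otimes\sigma_j)(\cdot)s_j^*$. Every irreducible sector is among the $\rho_j$, by Step 2. As $A$ is arbitrary, it has finite dimension on every arc in which it is localized.

The operators $r_j:=s_j^*v$ form a basis of the left $R$-module $\widehat R$. They lie in $\Hom(\id,\rho_j\sigma_j)$, because they commute with the algebras of the two complementary arcs. We now regard $\rho_j$ and $\sigma_j$ as irreducible endomorphisms of the algebra of an arc containing $A\cup B$. Frobenius reciprocity shows that they are conjugate, and that $\Hom(\id,\rho_j\sigma_j)$ is one-dimensional. Since the $r_j$ are linearly independent over $R$, no sector occurs twice among the $\rho_j$.
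\end{proof}

\section{The reflected arc}\label{sec:fold}

In this section, $Y$ is the net of a completely rational state with index $\mu$. For an arc $I$, we denote by $L^2_I$ the standard form of $M:=Y(I)$, with modular conjugation $J$, and we write $y^\circ:=JyJ$. We think of $L^2_I$ as the Hilbert space of the circle obtained by gluing $I$ to its mirror image. To a subarc $K\subseteq I$ we assign the algebra of $K$ and its reflection,
\[
F_I(K):=Y(K)\vee Y(K)^\circ\subseteq\BB(L^2_I).
\]
For a partition of $I$ into arcs, these algebras commute and generate $\BB(L^2_I)$. In particular, they are factors. Our first lemma says that the two ends of the reflected arc are independent of each other and of its middle part.

\begin{lemma}\label{lem:ends}
Let $I=A\cup a\cup g\cup b\cup B$ be a partition into consecutive arcs, and put $I_1:=A\cup a$ and $I_2:=b\cup B$. Then there is an isomorphism
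\[
F_I(A)\vee F_I(B)\cong F_{I_1}(A)\vt F_{I_2}(B)
\]
that preserves the generators $y$ and $y^\circ$, for $y$ in $Y(A)$ or $Y(B)$.
\end{lemma}

\begin{proof}
Choose a type I factor $N$ with $Y(g)\subseteq N\subseteq Y(a\cup g\cup b)$. Then $M_0:=N'\cap M$ contains $R:=R(A,B)$, and we have
\[
M=N\vt M_0\qquad\text{and}\qquad\widehat R(I_1,I_2)=Y(g)'\cap M=(Y(g)'\cap N)\vt M_0 .
\]
Hence, as $R$-$R$-bimodules, both $L^2_I$ and $L^2(\widehat R(I_1,I_2))$ are multiples of $L^2(M_0)$. A generator $v$ for $(a,b)$ commutes with $R$, and it is a generator for $(I_1,I_2)$ by Lemma~\ref{lem:generator}. Therefore, $\xi\mapsto v^*\xi$ is a unitary $R$-$R$-bimodule map
\[
L^2_{I_1}\otimes L^2_{I_2}=L^2(R(I_1,I_2))\longrightarrow L^2(\widehat R(I_1,I_2)).
\]
So the bimodules $L^2_I$ and $L^2_{I_1}\otimes L^2_{I_2}$ are quasi-equivalent, which is the claim.
\end{proof}

Next we recall the canonical implementation of an endomorphism $\rho$ of $M$ of finite dimension, see \cite[Appendix A]{GL96}. Let $\Phi_\rho$ be the standard left inverse of $\rho$. There is an isometry $i(\rho)$ of $L^2_I$ that sends $\varphi^{1/2}$ to $(\varphi\circ\Phi_\rho)^{1/2}$, for every normal state $\varphi$. It satisfies
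\begin{equation}\label{eq:canonical}
i(\rho)\,yz^\circ=\rho(y)\rho(z)^\circ\,i(\rho),\qquad i(\rho)^*y\,i(\rho)=\Phi_\rho(y),\qquad i(\rho\sigma)=i(\rho)i(\sigma)
\end{equation}
for $y,z\in M$. Thus, $i(\rho)$ creates an anyon together with its mirror image. It is analogous to the lift of doubled paths in \cite[Appendix A]{KLW23}. For irreducible $\lambda$ and $\nu$ of finite dimension, Frobenius reciprocity gives
\begin{equation}\label{eq:frobenius}
\bigl\{t\in\BB(L^2_I)\bigm| t\,yz^\circ=\lambda(y)\nu(z)^\circ\,t\ \text{ for all }y,z\in M\bigr\}=
\begin{cases}\C\, i(\lambda)&\text{if }\lambda=\nu,\\ 0&\text{if }\lambda\not\cong\nu.\end{cases}
\end{equation}

\begin{proposition}\label{prop:fold}
Let $I=A\cup S\cup B$ be a partition into consecutive arcs.
\begin{enumerate}[\normalfont(a)]
\item $F_I(S)$ is naturally isomorphic to $Y(S)\vt Y(S)^\circ$.
\item $F_I(S\cup B)'=F_I(A)$.
\item $F_I(A)\vee F_I(B)\subseteq F_I(S)'$ is a subfactor of index $\mu$.
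\end{enumerate}
\end{proposition}

\begin{proof}
We drop the subscript $I$, and write $R\subseteq\widehat R$ for the inclusion of the pair $(A,B)$. Choose a type I factor $N$ with $Y(S)\subseteq N\subseteq M$, and write $M=N\vt M_0$. Then $F(S)$ acts on the first factor of $L^2_I=L^2(N)\otimes L^2(M_0)$, and $\BB(L^2(N))=N\vt N^\circ$. This proves (a). Since $\widehat R=(Y(S)'\cap N)\vt M_0$, it also proves
\begin{equation}\label{eq:commutant}
F(S)'=\widehat R\vee\widehat R^\circ .
\end{equation}

We put $F:=F(A)\vee F(B)$, which is $F(A)\vt F(B)$ by Lemma~\ref{lem:ends}. A sector $\lambda_A$ acts on $Y(A)$ by conjugation with a unitary in $M$ that transports it to $S$. It therefore extends to a normal endomorphism of $F(A)$ that fixes $Y(A)^\circ$. The same applies to $B$ and to the mirror images. In this way, the Q-system $\theta$ of Proposition~\ref{prop:twocone} and its mirror image $\theta^\circ$ become Q-systems on $F$. Let $\widehat F$ be the extension of their product. By (Q1), (Q3) and \eqref{eq:commutant}, there is a normal surjection $\widehat F\to F(S)'$. It identifies $F(S)'$ with a direct summand of $\widehat F$.

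Let $t\in F(S\cup B)'=F(S)'\cap F(B)'$. As an element of $\widehat F$, it commutes with $F(B)$ and has a unique expansion
\[
t=\sum_{\lambda,\nu}t_{\lambda\nu}\,r_\lambda r_\nu^\circ,\qquad t_{\lambda\nu}\in F(A)\vt F(B).
\]
Comparing coefficients, we get $yz^\circ\,t_{\lambda\nu}=t_{\lambda\nu}\,\bar\lambda_B(y)\bar\nu_B(z)^\circ$ for $y,z\in Y(B)$. If $\omega$ is a normal functional on $F(A)$, then the slice $s=(\omega\otimes\id)(t_{\lambda\nu})\in F(B)$ satisfies the same relation. It even does so for all $y,z\in M$, because it commutes with $F(A\cup S)$. By \eqref{eq:frobenius}, these slices vanish for $\lambda\neq\nu$, and they span a space of dimension at most one for $\lambda=\nu$. Hence
\[
t=\sum_\lambda f_\lambda\,s_\lambda r_\lambda r_\lambda^\circ ,
\]
where $f_\lambda\in F(A)$ and $s_\lambda$ is such a slice. The operator $s_\lambda r_\lambda r_\lambda^\circ$ intertwines $yz^\circ$ with $\lambda_A(y)\lambda_A(z)^\circ$ for all $y,z\in M$, and so it is a multiple of $i(\lambda_A)$. We have shown that
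\begin{equation}\label{eq:span}
F(S\cup B)'\subseteq\sum_\lambda F(A)\,i(\lambda_A).
\end{equation}

Now let $\nu$ be an irreducible sector localized in $S\cup B$. By \eqref{eq:canonical}, $i(\nu)$ commutes with $F(A)$. It also commutes with each $i(\lambda_A)$, because $\nu\lambda_A=\lambda_A\nu$. Thus \eqref{eq:span} implies $i(\nu)\in F(S\cup B)$. The partition was arbitrary, and the two ends of $I$ play the same role. So $i(\nu)\in F(K)$ whenever $\nu$ is localized in a subarc $K$ that has an end point in common with $I$. In particular, $i(\lambda_A)\in F(A)$, and \eqref{eq:span} proves (b).

For (c), we consider the operator $r_\lambda^*\,i(\lambda_A)\,i(\bar\lambda_B)$, which we now know to lie in $F\vee\widehat R$. By \eqref{eq:canonical} it is non-zero, commutes with $M$, and intertwines $z^\circ$ with $(\lambda_A\bar\lambda_B(z))^\circ$. Hence it is a non-zero multiple of $r_\lambda^\circ$. So \eqref{eq:commutant} simplifies to $F(S)'=F\vee\widehat R$, and this is the image of the extension of $F$ by $\theta$ alone. Slicing as above and using \eqref{eq:frobenius} with $\nu=\id$, we see that $\theta$ is connected on $F$. By (Q2), the index is $\mu$.
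\end{proof}

\section{The condensate}\label{sec:condensate}

From now on, $\psi_1$ and $\psi_2$ are completely rational states with nets $X$ and $Y$. We fix a braided equivalence $\cC(\psi_1)\to\cC(\psi_2)$ of $\mathrm{C}^*$-tensor categories, and indicate it by a prime on objects and morphisms. By Proposition~\ref{prop:twocone}, both nets have the same index $\mu$. The net of the stack of $\psi_1$ with the complex conjugate state $\overline{\psi_2}$ is
\[
V(I):=X(I)\vt\overline{Y(I)} .
\]
It is completely rational with index $\mu^2$. We fix a point $\infty\in S^1\setminus D$, and call an arc \emph{bounded} if it does not contain $\infty$.

We localize representatives of the irreducible sectors in a bounded arc $K$, and choose isometries $s_\lambda\in V(K)$ with $\sum_\lambda s_\lambda s_\lambda^*=1$. The Longo--Rehren Q-system \cite[Prop.~4.10]{LR95} is given by $w_K:=s_{\id}$ and
\[
\theta_K:=\sum_\lambda s_\lambda(\lambda\otimes\overline{\lambda'})(\cdot)s_\lambda^*,\qquad
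x_K:=\sum_{\lambda,\nu,\kappa,t}\sqrt{\frac{d_\lambda d_\nu}{d_\kappa}}\;s_\lambda\,(\lambda\otimes\overline{\lambda'})(s_\nu)\,(t\otimes\overline{t'})\,s_\kappa^* .
\]
Here $t$ runs through an orthonormal basis of $\Hom(\kappa,\lambda\nu)$, and the long bar denotes complex conjugation. This Q-system is connected, with $\delta=\mu$. The sum over $t$ does not depend on the basis, and the equivalence preserves the braiding. Therefore $x_K$ is invariant under the braiding of $\theta_K$ with itself.

By \cite[Thm.~4.9]{LR95}, a Q-system with this invariance defines a local extension. Explicitly, we transport it to every bounded arc $K$ by a unitary $u$ in the algebra of a larger bounded arc, which replaces the generator $v$ by $v_K:=uv$. The factors
\[
Z(K):=V(K)\,v_K
\]
then increase with $K$, and they commute for disjoint arcs. For $K\subseteq I$ we have $Z(I)=V(I)v_K$, and (Q1) provides a normal embedding
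\begin{equation}\label{eq:gamma}
\gamma_K:Z(I)\to V(I),\qquad nv_K\mapsto\theta_K(n)x_K .
\end{equation}
For two subarcs $K$ of $I$, these embeddings are conjugate by a unitary in $V(I)$. Letting $I$ grow, we use one $\gamma_K$ to represent all these algebras on $H_V$. For an unbounded arc $I$, we then put $Z(I):=Z(I')'$.

\begin{lemma}\label{lem:condensate}
$Z$ is a completely rational net with index one.
\end{lemma}

\begin{proof}
Duality holds by definition. Let $I$ be unbounded, and let $K\subseteq I$ be bounded. Up to unitary equivalence, we may use $\gamma_K$ for the representation. The algebra $P:=\theta_K(V(I))x_K$ commutes with $Z(I')$, because $\theta_{I'}$ is the identity on $V(I)$ and $v_K$ commutes with $Z(I')$. We obtain a tower
\[
\theta_K(V(I))\subseteq P\subseteq Z(I)\subseteq V(I')'=V(I).
\]
Its total index is $\mu^2$, and its first and last steps have index $\mu$ each. Hence $Z(I)=P$. So for every arc $I$ and every bounded $K\subseteq I$, the factor $Z(I)$ is the extension of $V(I)$ by $\theta_K$. This shows that $Z(I)$ is injective and properly infinite, and that $Z$ is a net.

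Let $A$ and $B$ be separated. The sector $\theta_K$ is normal on an arc containing both, and hence on $V(A)\vt V(B)$. By (Q1)--(Q3), $Z(A)\vee Z(B)$ is the extension of this algebra by the product of two Q-systems, which is $Z(A)\vt Z(B)$. This is the split property. Finally, for $K\subseteq A$ we have the tower
\[
\theta_K(R_V(A,B))\subseteq R_Z(A,B)\subseteq\widehat R_Z(A,B)\subseteq\widehat R_V(A,B).
\]
Its total index is $d(\theta_K)^2\mu^2=\mu^4$. Its first step has index $\mu^2$, and so has its last step, as one sees by passing to commutants. Hence the middle step is an equality.
\end{proof}

It remains to put $Z$ on a lattice. A pure state $\zeta$ on a spin system $\fA_\zeta$ \emph{realizes} a net $Z$ if, for every finite partition $\cP$ of $S^1$ into arcs, some unitary carries $\fA_\zeta(a)''$ onto $Z(a)$ for all $a\in\cP$. Each condition in Definition~\ref{def:cr} involves only finitely many arcs at a time. So if $Z$ is completely rational, then $\zeta$ is completely rational with the same index.

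\begin{lemma}\label{lem:realization}
Every net $Z$ satisfying duality is realized by a pure state of qubits located at distinct points of $\Z^2$.
\end{lemma}

\begin{proof}
We use that a properly infinite injective factor is generated by a sequence of commuting unital copies of $M_2(\C)$ \cite{Con76,EW76}, and that any two unital embeddings of a matrix algebra into it are unitarily conjugate.

Let $\cP_1,\cP_2,\dots$ be successively finer partitions whose end points exhaust $D$. We construct nets $Z_n$, each unitarily conjugate to $Z$, and increasing finite sets $\Lambda_n\subseteq\Z^2$. For each $p\in\Lambda_n$ we construct a copy $M_p$ of $M_2(\C)$, such that these copies commute, and such that $M_p\subseteq Z_n(a)$ for the arc $a\in\cP_n$ containing the direction of $p$. We start with $Z_1=Z$ and $\Lambda_1=\emptyset$.

Suppose that stage $n$ is complete, and let $a\in\cP_n$. The tensor product of the $M_p$ with direction in $a$ has a second embedding into $Z_n(a)$, in which each $M_p$ lies in $Z_n(b)$ for the arc $b\in\cP_{n+1}$ containing its direction. Let $u_a\in Z_n(a)$ conjugate the second embedding into the given one. We put $Z_{n+1}:=\Ad(\prod_a u_a)Z_n$. Then $Z_{n+1}(a)=Z_n(a)$ for $a\in\cP_n$, and the existing $M_p$ are correctly placed for $\cP_{n+1}$.

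For each $b\in\cP_{n+1}$, the relative commutant of the existing $M_p$ in $Z_{n+1}(b)$ is generated by a sequence of commuting copies of $M_2(\C)$. We add finitely many of these, and place them at unused points of $\Z^2$ with direction in $b$. By Kaplansky's density theorem, we can add so many that the following holds for all $m\leq n$ and $a\in\cP_m$: the first $n$ terms of a fixed dense sequence in the unit ball of $Z_m(a)$ lie within $1/n$ of the unit ball of the algebra of the sites with direction in $a$. Here we use a fixed metric for the strong topology.

In the limit we obtain a representation of a spin system $\fA_\zeta$ with $\fA_\zeta(a)''=Z_n(a)$ for all $n$ and all $a\in\cP_n$. It is irreducible by duality, and we let $\zeta$ be any of its vector states.
\end{proof}

\section{The comparison circuit}\label{sec:circuit}

Let $\zeta$ be a state that realizes the net $Z$ of Lemma~\ref{lem:condensate}. In this section we connect $\psi_1$ to $\zeta\otimes\psi_2$. We work on the stack $\fB:=\fA_1\otimes\fA_\zeta\otimes\fA_2$ of the three spin systems, and we fix a trivial state on each of them. We let $\pi_\emptyset$ be the GNS representation of the resulting trivial extension of $\psi_1$, and $\pi_*$ that of $\zeta\otimes\psi_2$. The circuit will involve finitely many arcs. We take them to be unions of members of one partition $\cP$, and we identify $\fA_\zeta(a)$ with a weakly dense subalgebra of $Z(a)$ for all $a\in\cP$.

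Let $\cI$ be a finite family of mutually separated bounded arcs, which we call \emph{bubbles}. For $I\in\cI$, the algebra $V(I)\cong X(I)\vt Y(I)^\circ$ acts on
\[
H_X\otimes\bigotimes_{I\in\cI}L^2_I .
\]
We define a representation $\pi_\cI$ of $\fB$ as follows. Outside of the bubbles, $\fA_1$ acts on $H_X$. In a bubble $I$, the algebra $\fA_2(I)\subseteq Y(I)$ acts on $L^2_I$ from the left, and $\fA_\zeta(I)\subseteq Z(I)$ acts through an embedding $\gamma_K:Z(I)\to V(I)$ as in \eqref{eq:gamma}. These actions commute, and up to unitary equivalence they do not depend on the choice of $K\subseteq I$.

The remaining sites are those of $\fA_1$ inside the bubbles and those of $\fA_\zeta\otimes\fA_2$ outside. They act on an additional tensor factor, in the GNS representation of the fixed trivial states. This tensor factor splits along every partition of the circle. It affects neither duality nor the quasi-equivalences below, and we omit it from the notation. For the empty family we recover $\pi_\emptyset$.

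Our first step is the creation of a bubble.

\begin{lemma}\label{lem:create}
If $I$ is bounded and separated from the members of $\cI$, then $\pi_{\cI\cup\{I\}}\cong\pi_\cI\circ\alpha$ for an automorphism $\alpha$ supported in $I$.
\end{lemma}

\begin{proof}
We first show that, on $H_X\otimes L^2_I$,
\begin{equation}\label{eq:bubble}
\gamma_K(Z(I))\vee Y(I)=X(I)\vt\BB(L^2_I).
\end{equation}
The left hand side is contained in the right hand side. Let $t$ be in its commutant, so that $t\in\BB(H_X)\vt Y(I)^\circ$. The operator $s_\lambda^*tw_K$ intertwines the identity of $V(I)$ with $\lambda\otimes\overline{\lambda'}$. Slicing with normal functionals on $\BB(H_X)$ shows that it vanishes for $\lambda\neq\id$. For $\lambda=\id$, it is an element $t_0\in X(I)'\otimes1$. Hence $tw_K=w_Kt_0=t_0w_K$. Both $t$ and $t_0$ commute with $x_K^*\in\gamma_K(Z(I))$, and $x_K^*w_K=1$. Therefore $t-t_0=x_K^*(t-t_0)w_K=0$, which proves \eqref{eq:bubble}.

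We apply \eqref{eq:bubble} to all bubbles. Together with duality for $X$, it shows that $\pi_\cI$ and $\pi_{\cI\cup\{I\}}$ satisfy duality for $I$. On $\fB(I')$, the second representation is a multiple of the first. The claim follows from Lemma~\ref{lem:local}.
\end{proof}

Next we compare two neighboring bubbles with the single bubble that covers both.

\begin{lemma}\label{lem:merge}
Let $I=A\cup a\cup g\cup b\cup B$ be a partition of a bounded arc into consecutive arcs. Put $I_1:=A\cup a$, $I_2:=b\cup B$, and $S:=a\cup g\cup b$.
\begin{enumerate}[\normalfont(a)]
\item $\pi_{\{I_1,I_2\}}$ and $\pi_{\{I\}}$ are quasi-equivalent on $\fB(S')$.
\item $\pi_{\{I\}}$ and $\pi_*$ are quasi-equivalent on $\fB(S)$.
\item $\pi_{\{I_1,I_2\}}$ and $\pi_{\{I\}}$ satisfy duality for $S$ and for $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the embedding $\gamma_a$ for the bubbles $I$ and $I_1$, and $\gamma_b$ for $I_2$. In either representation, we write $P(S)$ and $P(S')$ for the von Neumann algebras generated by $\fB(S)$ and $\fB(S')$. We compare them with the following factors, which act on the same Hilbert spaces and describe the system before condensation:
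\[
\begin{array}{lll}
\text{two bubbles:}&W(S)=X(S)\vt F_{I_1}(a)\vt F_{I_2}(b),&W(S')=X(S')\vt F_{I_1}(A)\vt F_{I_2}(B),\\[1ex]
\text{one bubble:}&W(S)=X(S)\vt F_I(S),&W(S')=X(S')\vt\bigl(F_I(A)\vee F_I(B)\bigr).
\end{array}
\]
By Lemma~\ref{lem:ends}, the two versions of $W(S')$ are naturally isomorphic. By Proposition~\ref{prop:fold}, the index of $W(S)\subseteq W(S')'$ is $1$ for two bubbles and $\mu$ for one bubble.

The endomorphism $\theta_A$ of $V(A)$ extends to a normal endomorphism of $W(S')$ that fixes $V(B)$, $X(I')$, and the left actions of $Y(A)$ and $Y(B)$. Indeed, the extension is conjugation with a unitary in $V(I_1)$ that transports $\theta_A$ to $a$. In the same way, $\theta_B$ extends to $W(S')$, while $\theta_a$ and $\theta_b$ extend to $W(S)$.

We claim that the product Q-system $\theta_A\theta_B$ on $W(S')$ is connected. It suffices to check this for two bubbles. The summands of $\theta_A\theta_B$ are labeled by pairs $(\lambda_1,\lambda_2)$ of irreducible sectors. An intertwiner in $W(S')$ from the identity to such a summand commutes with $W(S)$. For $j=1,2$, it is therefore a $Y(I_j)$-bimodule map from a multiple of $L^2_{I_j}$ to a multiple of $L^2_{I_j}$ with the right action twisted by $\lambda_j'$. By \eqref{eq:frobenius} it vanishes unless both labels are trivial, and in that case it is a scalar. This proves the claim. For two bubbles, the same argument shows that $\theta_a\theta_b$ is connected on $W(S)$.

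Our embeddings are the identity on $V(A)$ and $V(B)$. Hence $P(S')$ is generated by $W(S')$ and the images of $v_A$ and $v_B$. These images satisfy \eqref{eq:relations} for the extended Q-systems, as one checks on the generators of $W(S')$. They also commute: for two bubbles they lie in $V(I_1)$ and $V(I_2)$, and for one bubble we use that $Z(A)$ and $Z(B)$ commute. By (Q1)--(Q3), $P(S')$ is in both cases the extension of $W(S')$ by $\theta_A\theta_B$. This proves (a), and it shows that
\[
[P(S'):W(S')]=\mu^2 .
\]

On $W(S)$, we let $\Theta$ be the Q-system $\theta_a\theta_b$ for two bubbles, and $\theta_a$ for one bubble. By construction, $P(S)$ is the image of the extension of $W(S)$ by $\Theta$ under the embedding of (Q1). For one bubble, $W(S)\cong V(S)\vt Y(S)$ by Proposition~\ref{prop:fold}(a). So $\Theta$ is connected also in this case, and its extension is $Z(S)\vt Y(S)$. This proves (b).

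For (c) we consider the tower of factors
\[
\Theta(W(S))\subseteq P(S)\subseteq P(S')'\subseteq W(S')' .
\]
Its first step has index $d(\Theta)$, its last step has index $\mu^2$, and its total index is $d(\Theta)^2\,[W(S')':W(S)]$. Thus
\[
[P(S')':P(S)]=\frac{d(\Theta)\,[W(S')':W(S)]}{\mu^2}.
\]
The numerator is $\mu^2\cdot1$ for two bubbles and $\mu\cdot\mu$ for one bubble. In both cases, $P(S)=P(S')'$.
\end{proof}

\begin{proposition}\label{prop:circuit}
The states $\psi_1$ and $\zeta\otimes\psi_2$ are in the same phase.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. We partition the circle into consecutive arcs $B_1,g_1,\dots,B_n,g_n$ of length less than $\varepsilon/2$, with $n\geq3$ and $\infty\in g_n$. We enlarge each $g_k$ slightly on both sides, and obtain mutually separated arcs $S_k$ of length less than $\varepsilon$. We put $K_k:=B_1\cup g_1\cup\dots\cup g_{k-1}\cup B_k$.

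Lemma~\ref{lem:create} provides automorphisms $\alpha_k$ supported in $B_k$ such that
\[
\pi_{\{K_1\}}\cong\pi_\emptyset\circ\alpha_1\qquad\text{and}\qquad\pi_{\{K_k,B_{k+1}\}}\cong\pi_{\{K_k\}}\circ\alpha_{k+1}\quad(k<n).
\]
By Lemma~\ref{lem:merge}(a), (c) and Lemma~\ref{lem:local}, there are automorphisms $\beta_k$ supported in $S_k$ such that
\[
\pi_{\{K_{k+1}\}}\cong\pi_{\{K_k,B_{k+1}\}}\circ\beta_k\quad(k<n).
\]
To close the last gap, we apply Lemma~\ref{lem:merge}(b), (c) with $I=K_n$ and $S=S_n'$. Since $\pi_*$ satisfies duality for $S_n$, Lemma~\ref{lem:local} gives $\pi_*\cong\pi_{\{K_n\}}\circ\beta_n$, with $\beta_n$ supported in $S_n$. For $j\geq k+2$, the automorphisms $\beta_k$ and $\alpha_j$ have disjoint supports and commute. Hence
\[
\pi_*\cong\pi_\emptyset\circ\alpha_1(\alpha_2\beta_1)(\alpha_3\beta_2)\cdots(\alpha_n\beta_{n-1})\beta_n
=\pi_\emptyset\circ(\alpha_1\cdots\alpha_n)(\beta_1\cdots\beta_n).
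\]
By Kadison's transitivity theorem, pure states with equivalent GNS representations differ by an inner automorphism. So the two trivial extensions are related by an $\varepsilon$-circuit.
\end{proof}

The results announced in the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Let $\psi$ be a completely rational state without non-trivial irreducible sectors. By Proposition~\ref{prop:twocone}, this means that its index is one. We apply Proposition~\ref{prop:circuit} to $\psi_2=\psi$ and a trivial state $\psi_1$. Here $Z=V$, and this net is realized by $\psi_1\otimes\overline\psi$. Thus $\overline\psi\otimes\psi$ is in the trivial phase, and $\psi$ is invertible.

Now assume (a) of Theorem~\ref{thm:main}. By Lemmas~\ref{lem:condensate} and \ref{lem:realization}, the net $Z$ is realized by a completely rational state $\zeta$ of index one. We have just seen that $\zeta$ is invertible, and Proposition~\ref{prop:circuit} gives (b). The converse implications are Proposition~\ref{prop:converse}.
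\end{proof}

We end with three remarks.

\begin{remark}
The two ingredients of the anyon theory enter Lemma~\ref{lem:merge} at different places. The braiding ensures that $v_A$ and $v_B$ commute inside a single bubble, which is why the merging cannot be detected from outside of $S$. The equality $\mu=\sum_\lambda d_\lambda^2$ ensures that the condensation makes up exactly for the failure of duality in Proposition~\ref{prop:fold}(c).
\end{remark}

\begin{remark}
The proof shows that $\zeta\otimes\overline\zeta$ is in the trivial phase. Consequently, the phase of the doubled state $\psi\otimes\overline\psi$ depends only on $\cC(\psi)$, without any invertible ambiguity.
\end{remark}

\begin{remark}\label{rem:scope}
Since Theorem~\ref{thm:main} is a statement about phases, it applies to every phase that contains a completely rational state. However, the automorphisms of Lemma~\ref{lem:local} are localized only in the angular direction, and Lemma~\ref{lem:realization} gives no control over the decay of correlations. We have therefore not shown that $\zeta$ is the ground state of a gapped local Hamiltonian, or that the circuit is generated by a local Hamiltonian. Neither do we classify the invertible phases themselves.
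\end{remark}

\appendix

\section{The invariance of the anyon theory}

In this appendix we prove the easier halves of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Statements of this kind are due to \cite{Oga22,NO22,BGNW25}. We include an argument because in Definition~\ref{def:phase} the automorphism is allowed to depend on $\varepsilon$.

\begin{lemma}\label{lem:stack}
Let $\psi$ be completely rational, and let $\zeta$ be trivial, or completely rational of index one. Then $\zeta\otimes\psi$ is completely rational, and $\cC(\zeta\otimes\psi)\simeq\cC(\psi)$.
\end{lemma}

\begin{proof}
The conditions of Definition~\ref{def:cr} pass to tensor products, and the index is multiplicative. The functor $\rho\mapsto\id\otimes\rho$ is braided and fully faithful. By Proposition~\ref{prop:twocone}, the sum of the squared dimensions is the same on both sides. So the functor is essentially surjective.
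\end{proof}

\begin{lemma}\label{lem:invariance}
Completely rational states in the same phase have equivalent anyon theories.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stack}, we may assume that the states themselves are related by an $\varepsilon$-circuit, for a small $\varepsilon$. We discard its inner part and use the rest to identify the GNS representations. We obtain one irreducible $\mathrm{C}^*$-algebra with two families of cone algebras. The algebra of an arc in either family is contained in the algebra, in the other family, of every arc that contains its $2\varepsilon$-neighborhood.

Let $\rho$ be an irreducible sector for the first family. Localizing it in two short arcs far apart, we see that for the second family it can be localized in each of two separated arcs. This is all that is used in Step 2 of the proof of Proposition~\ref{prop:twocone}. That step shows that $\rho$ is contained in a sector for the second family, and so it is such a sector. By symmetry, both families have the same irreducible sectors, and they have the same intertwiners. For sectors localized in a fixed short arc, the tensor product is computed from the normal extensions to a surrounding half circle, and the braiding from a unitary that transports one sector to a distant arc in this half circle. Neither depends on the family.
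\end{proof}

\begin{proposition}\label{prop:converse}
An invertible, completely rational state $\zeta$ has no non-trivial irreducible sector. Moreover, {\normalfont(b)} implies {\normalfont(a)} in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Let $\pi$ be the GNS representation of $\zeta$, and let $\varepsilon$ be small. Since $\zeta$ is invertible, there is an irreducible representation $\pi'$ of a second spin system, and an $\varepsilon$-circuit $\alpha$ without inner part, such that $\pi_0:=(\pi\otimes\pi')\circ\alpha$ is the GNS representation of a trivial state. Let $\rho$ be an irreducible sector of $\zeta$, and let $I$ be an arc such that $I$ and $I'$ are both longer than $5\varepsilon$. The irreducible representation $(\rho\otimes\pi')\circ\alpha$ is quasi-equivalent to $\pi_0$ on the algebras of both $I$ and $I'$. In $\pi_0$, these generate type I factors that are each other's commutant. Hence $(\rho\otimes\pi')\circ\alpha\cong\pi_0$, and so $\rho\cong\pi$.

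By Proposition~\ref{prop:twocone}, $\zeta$ has index one. If (b) holds, then Lemmas~\ref{lem:invariance} and \ref{lem:stack} give $\cC(\psi_1)\simeq\cC(\zeta\otimes\psi_2)\simeq\cC(\psi_2)$.
\end{proof}

\begin{thebibliography}{BGNW25}
\small

\bibitem[BDH15]{BDH15} A.~Bartels, C.~L.~Douglas, A.~Henriques, \emph{Conformal nets I: coordinate-free nets}. Int. Math. Res. Not. (2015). arXiv:1302.2604.

\bibitem[BGNW25]{BGNW25} S.~Bachmann, A.~Getz, P.~Naaijkens, N.~Wray, \emph{Stacking and the triviality of invertible phases}. Preprint (2025).

\bibitem[BKLR15]{BKLR15} M.~Bischoff, Y.~Kawahigashi, R.~Longo, K.-H.~Rehren, \emph{Tensor categories and endomorphisms of von Neumann algebras}. Springer (2015).

\bibitem[Con76]{Con76} A.~Connes, \emph{Classification of injective factors}. Ann. of Math. 104 (1976), 73--115.

\bibitem[DH11]{DH11} C.~L.~Douglas, A.~Henriques, \emph{Topological modular forms and conformal nets}. arXiv:1103.4187.

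\bibitem[EW76]{EW76} G.~A.~Elliott, E.~J.~Woods, \emph{The equivalence of various definitions for a properly infinite von Neumann algebra to be approximately finite dimensional}. Proc. Amer. Math. Soc. 60 (1976), 175--178.

\bibitem[FRS89]{FRS89} K.~Fredenhagen, K.-H.~Rehren, B.~Schroer, \emph{Superselection sectors with braid group statistics and exchange algebras I}. Comm. Math. Phys. 125 (1989), 201--226.

\bibitem[GL96]{GL96} D.~Guido, R.~Longo, \emph{The conformal spin and statistics theorem}. Comm. Math. Phys. 181 (1996), 11--35.

\bibitem[JST26]{JST26} C.~Jones, N.~Sopenko, R.~Thorngren, \emph{Quantum cellular automata and invertible phases of matter}. arXiv:2608.26456.

\bibitem[Kit06]{Kit06} A.~Kitaev, \emph{Anyons in an exactly solved model and beyond}. Ann. Physics 321 (2006), 2--111.

\bibitem[KLM01]{KLM01} Y.~Kawahigashi, R.~Longo, M.~M\"uger, \emph{Multi-interval subfactors and modularity of representations in conformal field theory}. Comm. Math. Phys. 219 (2001), 631--669.

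\bibitem[KLW23]{KLW23} P.~Kristel, M.~Ludewig, K.~Waldorf, \emph{A representation of the string 2-group}. arXiv preprint (August 2023).

\bibitem[KR24]{KR24} I.~H.~Kim, D.~Ranard, \emph{Classifying 2D topological phases: mapping ground states to string-nets}. Preprint (2024).

\bibitem[Lon94]{Lon94} R.~Longo, \emph{A duality for Hopf algebras and for subfactors I}. Comm. Math. Phys. 159 (1994), 133--150.

\bibitem[LR95]{LR95} R.~Longo, K.-H.~Rehren, \emph{Nets of subfactors}. Rev. Math. Phys. 7 (1995), 567--597.

\bibitem[Naa11]{Naa11} P.~Naaijkens, \emph{Localized endomorphisms in Kitaev's toric code on the plane}. Rev. Math. Phys. 23 (2011), 347--373.

\bibitem[Naa13]{Naa13} P.~Naaijkens, \emph{Kosaki--Longo index and classification of charges in 2D quantum spin models}. J. Math. Phys. 54 (2013), 081901.

\bibitem[NO22]{NO22} P.~Naaijkens, Y.~Ogata, \emph{The split and approximate split property in 2D systems: stability and absence of superselection sectors}. Comm. Math. Phys. 392 (2022), 921--950.

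\bibitem[Oga22]{Oga22} Y.~Ogata, \emph{A derivation of braided $C^*$-tensor categories from gapped ground states satisfying the approximate Haag duality}. J. Math. Phys. 63 (2022), 011902.

\bibitem[Pow67]{Pow67} R.~T.~Powers, \emph{Representations of uniformly hyperfinite algebras and their associated von Neumann rings}. Ann. of Math. 86 (1967), 138--171.

\bibitem[Sop24]{Sop24} N.~Sopenko, \emph{An index for invertible phases of two-dimensional quantum spin systems}. arXiv:2410.02059.

\bibitem[Sop25]{Sop25} N.~Sopenko, \emph{Reflection positivity and a refined index for 2d invertible phases}. arXiv:2509.01711.

\bibitem[Wen16]{Wen16} X.-G.~Wen, \emph{A theory of 2+1D bosonic topological orders}. Natl. Sci. Rev. 3 (2016), 68--106.

\end{thebibliography}

\end{document}
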